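# The geometric genus of Drinfeld modular varieties of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the regular differential forms of top degree on a smooth compactification of the Drinfeld modular variety $M^r(N)$, for all ranks $r\ge2$ and all non-constant levels $N\in\mathbb F_q[T]$. They are given by explicit polynomials in the Eisenstein series of weight one. Their residues identify them with the top homology, in characteristic $p$, of the quotient of the Bruhat–Tits building by $\Gamma(N)$. Below the top degree, the $p$-local homology of that quotient is that of the loop space of $B\mathrm{SL}(\mathbb F_q[T]/N)^+$. This yields a closed formula for the geometric genus. If $N$ is squarefree or $r\le3$, the regular forms are spanned by the reductions of the integral cuspidal automorphic forms that are Steinberg at infinity. If $N$ is not squarefree and $r\ge4$ is even, there are more. For $r=4$ the excess is the $p$-rank of $K_3(\mathbb F_q[T]/N)$.

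## 0. Introduction.

(0.1) Over $A=\mathbb F_q[T]$ there are two theories of modular forms. Drinfeld modular forms take values in characteristic $p$, and automorphic forms take values in characteristic $0$. In rank two they meet in a theorem of Gekeler and Reversat [13], which builds on Teitelbaum [25]: the holomorphic differentials on the modular curve $\overline M^2(N)$ are obtained by reducing the integer-valued cuspidal harmonic cochains modulo $p$. In particular, the genus counts automorphic forms. Its value is due to Goss and Gekeler, see [11], (8.4.2).

In [11], Gekeler compactifies $M^r(N)$ by means of Eisenstein series. He closes with these numerical results in rank two, and points out how little is known for $r>2$. Here we determine the holomorphic differentials of top degree and the genus in every rank. The expected generalization of the rank-two theorem holds for squarefree level. In general it needs a correction, which comes from algebraic $K$-theory.

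(0.2) Fix $r\ge2$ and a monic $N\in A$ of degree $d\ge1$, and put $n=r-1$. The variety $M=M^r(N)=\Gamma(N)\backslash\Omega^r$ is smooth and affine of dimension $n$ over $C_\infty$. By Fukaya, Kato and Sharifi ([9], Theorem 1.3.5) it is open and dense in a smooth proper variety $X$. The space $H^0(X,\Omega^n_X)$ does not depend on the choice of $X$. Its dimension is the *geometric genus* $p_g(M)$.

Let $\mathcal{BT}$ be the Bruhat–Tits building of $\mathrm{PGL}(r,K_\infty)$, and put $Y=\Gamma(N)\backslash\mathcal{BT}$. Simplices of dimension $n$ and $n-1$ are called *alcoves* and *panels*. A *harmonic cochain* is a function on the alcoves of $\mathcal{BT}$ whose values on the $q+1$ alcoves through any panel sum to zero.

Let $H_!(N)$ be the group of $\mathbb Z$-valued, $\Gamma(N)$-invariant harmonic cochains with finite support modulo $\Gamma(N)$. Its rank $m_r(N)$ is the multiplicity of the Steinberg representation in the cusp forms on $\Gamma(N)\backslash\mathrm{PGL}(r,K_\infty)$, see [15], [1], [18]. For an $n$-cycle $z$ on $Y$ we define a function on the alcoves of $\mathcal{BT}$ by
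$$z^\sharp(\sigma)=\#\Gamma(N)_\sigma\cdot z(\sigma).$$

**Theorem A.** *The residue map is an isomorphism from $H^0(X,\Omega_X^n)$ onto*
$$\{z^\sharp\mid z\in H_n(Y,C_\infty)\}\cong H_n(Y,C_\infty).$$
*Each regular $n$-form is $f\,d\omega_1\wedge\dots\wedge d\omega_n$, where $f$ is a homogeneous polynomial of degree $r$ in the Eisenstein series of weight one and level $N$.*

(0.3) Let $\mathcal K$ be the loop space of Quillen's space $B\mathrm{SL}(A/N)^+$. It is connected, with $\pi_j(\mathcal K)=K_{j+1}(A/N)$ for $j\ge1$.

**Theorem B.** *For $j\le r-2$ we have $H_j(Y,\mathbb Z_{(p)})\cong H_j(\mathcal K,\mathbb Z_{(p)})$.*

Write $N=\prod\mathfrak p^{e_{\mathfrak p}}$, and let $P_k(t)$ be the mod $p$ Poincaré series of the Eilenberg–MacLane space $K(\mathbb Z/p,k)$, which is known explicitly [6]. Define
$$\rho_i=\sum_{\mathfrak p\mid N}[A/\mathfrak p:\mathbb F_p]\cdot\#\{1\le j\le ie_{\mathfrak p}\ :\ p\nmid j,\ e_{\mathfrak p}\nmid j\},$$
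$$\sum_{j\ge0}\beta_jt^j=\prod_{i\ge2}P_{2i-2}(t)^{\rho_i},\qquad \psi(k)=\prod_{i=1}^k(q^i-1).$$

**Theorem C.** *There is an exact sequence*
$$0\to H_!(N)\otimes C_\infty\to H^0(X,\Omega^n_X)\to H_{r-2}(\mathcal K,\mathbb Z)[p]\otimes C_\infty\to0.$$
*The last term vanishes if $N$ is squarefree or $r\le3$. It is non-zero if $N$ is not squarefree and $r\ge4$ is even. In all cases*
$$p_g(M^r(N))=m_r(N)+\sum_{j=1}^{r-2}(-1)^{r-j}\beta_j,$$
*and*
$$m_r(N)=(-1)^r+(q-1)\,\#\mathrm{SL}(r,A/N)\sum_{r_1+\dots+r_k=r}\frac{(-1)^{k-1}\,q^{-d\sum_{a<b}r_ar_b}}{\psi(r_1)\cdots\psi(r_k)},$$
*where the sum is over all ordered partitions of $r$ into positive integers.*

(0.4) Two observations carry the proofs.

* (i) On Gekeler's fundamental domain, the asymptotics of products of $r$ Eisenstein series reproduce the boundary maps of a small complex that computes the homology of $Y$.
* (ii) In characteristic $p$, this complex is a direct summand of a chain complex for Volodin's space of the ring $A/N$. Suslin's stability theorem for that space holds in just the range we need.

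Section 1 constructs the complex, and Section 2 proves Theorem B. Section 3 treats the products of Eisenstein series. Section 4 gives a criterion for regularity on $X$ and proves Theorem A. Theorem C and some examples follow in Section 5.

(0.5) We comment on earlier work. The foundations for modular forms of higher rank are in [11] and [4]. Pink [20] described the cusp forms of level $T^e$ through reciprocals of torsion points and computed their dimensions. Already for $r=2$, however, the regular differentials form a proper subspace of the cusp forms. For the expected relation between cusp forms and harmonic cochains, and for Gräf's residue map in rank three, see [5].

Theorem B with rational coefficients is a case of Harder's vanishing theorem [15]. Given that theorem, the formula for $m_r(N)$ is an Euler characteristic computation. The new point in Theorem B is the torsion.

Residues on buildings are studied over $p$-adic fields in [8]. The method of Lemma 3.6, reduction to logarithmic forms on the semistable model, is that of Grosse-Klönne [14]. Our model of Volodin's space is essentially Wagoner's [2]. The idea of looking for $K$-theory in $Y$ was suggested by the work of Clausen and Ørsnes Jansen [7] on the reductive Borel–Serre compactification.

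**Notation.**

* $\mathbb F=\mathbb F_q$ has characteristic $p$, and $K_\infty=\mathbb F((T^{-1}))$. Its completed algebraic closure is $C_\infty$, with $|T|=q$ and residue field $\overline{\mathbb F}$.
* $R=A/N$, $\Gamma=\mathrm{GL}(r,A)$, and $G=\Gamma/\Gamma(N)=\{g\in\mathrm{GL}(r,R)\mid\det g\in\mathbb F^*\}$.
* $B\subset\mathrm{GL}(r,\mathbb F)$ is the upper triangular group, and $\mathfrak S$ is the group of permutation matrices, with length function $\ell$.
* A subset $I\subset[n]=\{1,\dots,n\}$ divides $\{1,\dots,r\}$ into blocks, by cutting after each $i\in I$.
* $L_I\subset P_I\subset\mathrm{GL}(r,\mathbb F)$ are the block diagonal and block upper triangular groups. $U_I\subset G$ is the group of block upper triangular matrices **over $R$** with identity blocks on the diagonal.
* $\mathfrak S_I=\mathfrak S\cap L_I$ has longest element $w_I$.
* Points $\boldsymbol\omega\in\Omega^r$ are columns with $\omega_r=1$.

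## 1. The quotient of the building.

(1.1) The Weyl chamber $\mathcal W=\{x_1\ge\dots\ge x_r=0\}$ in the standard apartment is a strict fundamental domain for $\Gamma$ on $\mathcal{BT}$ ([22]; [10], (2.1)). The stabilizer of $x\in\mathcal W$ is
$$\Gamma_x=\{\gamma\in\Gamma\mid\deg\gamma_{ij}\le x_i-x_j\text{ for all }i,j\}.$$
Let $G_x$ be its image in $G$.

As $\Gamma$ preserves the types of vertices, we use them to orient all simplices. An $n$-cycle on $Y$ is then a finitely supported function on the alcoves of $Y$ whose values around each panel of $Y$ sum to zero.

Let $\sigma_0=\{x\in\mathcal W\mid x_1\le1\}$. We call its $\Gamma$-translates *basic*. Since $\Gamma_{\sigma_0}=B$, the basic alcoves of $Y$ are indexed by $G/B$.

**1.2 Lemma.** *Let $k$ be a commutative ring.*

(i) *Every value of a $k$-valued harmonic cochain, or of an $n$-cycle on $Y$, is a $\mathbb Z$-linear combination of its values on basic alcoves.*

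(ii) *For $z\in H_n(Y,k)$, the function $z^\sharp$ is harmonic and agrees with $z$ on basic alcoves. The map $z\mapsto z^\sharp$ is injective, and it maps $H_n(Y,\mathbb Z)$ onto $H_!(N)$.*

*Proof.* (i) Let $\sigma\ne\sigma_0$ be an alcove in $\mathcal W$. One of its walls separates it from $\sigma_0$. This wall has an equation $x_i-x_j=m$ with $i<j$ and $m\ge1$, and $x_i-x_j\ge m$ on $\sigma$. Let $\sigma'\subset\mathcal W$ be the mirror image of $\sigma$, and $\tau$ the common panel.

The elementary matrices with entry $cT^m$ at $(i,j)$, where $c\in\mathbb F$, fix $\sigma$. They move $\sigma'$ through the $q$ other alcoves containing $\tau$. Hence, for $\gamma\in\Gamma$, the relation at $\gamma\tau$ expresses the value at $\gamma\sigma$ through values at translates of $\sigma'$. Use induction on the number of walls separating $\sigma$ from $\sigma_0$.

(ii) The sum of $z^\sharp$ around a panel $\tau$ is $\#\Gamma(N)_\tau$ times the sum of $z$ around its image. Basic alcoves have trivial stabilizer in $\Gamma(N)$, so injectivity follows from (i). Each element of $H_!(N)$ equals $z^\sharp$ for a rational cycle $z$. This cycle is integral on basic alcoves, hence everywhere by (i). $\square$

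For $r=2$, compare [12].

(1.3) Let $H$ be a finite group and $\Sigma$ a polyhedron with a family of subgroups $H_x\subset H$, $x\in\Sigma$. Write $H*\Sigma$ for the quotient of $H\times\Sigma$ by the relations $(h,x)\sim(hh',x)$, $h'\in H_x$. Call the family *good* if, for each subset $E\subset H$,
$$\Sigma^E=\{x\in\Sigma\mid E\subset H_x\}$$
is a closed subpolyhedron which is empty or contractible.

For a good family, the nerve theorem applies to the covering of $H*\Sigma$ by the translates of $\Sigma$. So $H*\Sigma$ is homotopy equivalent to the simplicial complex $\mathcal N(H,\{H_x\})$ whose simplices are the non-empty subsets of the cosets $hH_x$. The equivalence is a zigzag through the homotopy colimit of the covering. It is therefore $H$-equivariant, and natural for maps that respect the coverings.

We have $Y=G*\mathcal W$. To get a smaller model, attach to $u\in[0,1]^n$ the data
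$$I(u)=\{i\mid u_i=1\},\qquad J(u)=\{i\mid u_i>0\},\qquad Q_u=P_{J(u)}U_{I(u)}.$$
Let $Y'=G*[0,1]^n$, formed with the groups $Q_u$.

**1.4 Proposition.** *The map $\kappa:\mathcal W\to[0,1]^n$ given by $\kappa(x)_i=\min\{1,n(x_i-x_{i+1})\}$ induces a homotopy equivalence $Y\to Y'$.*

*Proof.* An element $g\in G$ lies in $G_x$ if and only if its lift with entries of degree $<d$ satisfies the inequalities in (1.1). Indeed, these force the determinant of the lift to be constant. So the sets $\mathcal W^E$ are convex, and $\{G_x\}$ is good.

Label the vertices of the cube by the subsets $I\subset[n]$. Then $Q_u$ is the intersection of the groups $L_IU_I$ over the vertices $I$ of the smallest face containing $u$. Given $E$, let $I_E$ be the set of all cuts for which $E$ is block upper triangular. If $E\subset L_IU_I$, then $I\subset I_E$, and $E\subset L_{I'}U_{I'}$ whenever $I\subset I'\subset I_E$. Thus $([0,1]^n)^E$ is empty or star-shaped about the vertex $I_E$, and $\{Q_u\}$ is good.

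Within a block of $I(\kappa(x))$, the coordinates of $x$ differ by less than $1$. Therefore $G_x\subset Q_{\kappa(x)}$, and the map $Y\to Y'$ is defined. Conversely, $L_IU_I=G_x$ if $x_i-x_{i+1}$ equals $d$ for $i\in I$ and $0$ otherwise. So the two nerves coincide. $\square$

(1.5) The cells of $Y'$ are indexed by pairs $I\subset J\subset[n]$ and cosets in $G/P_JU_I$. The boundary operator is $\partial'+\partial''$, where $\partial'$ collects the faces $u_i=0$ and $\partial''$ the faces $u_i=1$. For fixed $I$, the $\partial'$-complex is a sum of $[G:L_IU_I]$ copies of the augmented chain complex of the Tits building of $L_I$. By the Solomon–Tits theorem it has homology only at $J=[n]$.

For functions $c$ on $G/B$ and $w\in\mathfrak S$, put $(\mathcal T_wc)(g)=\sum_{h\in BwB/B}c(gh)$. The homology just mentioned is
$$S_I(k)=\{c:G/BU_I\to k\ \mid\ \mathcal T_wc=\mathrm{sgn}(w)c\ \text{ for all }w\in\mathfrak S_I\}.$$
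Indeed, $\partial'c=0$ is this condition for the simple reflections, and $\mathcal T_w$ is multiplicative along reduced words.

Hence $H_*(Y,k)$ is the homology of the subcomplex $S_\bullet(k)=\bigoplus_I S_I(k)$, with $S_I$ in degree $n-\#I$. Up to the usual cubical signs, its differential consists of the following maps for $\#(J\setminus I)=1$:
$$\Delta_J:S_I\to S_J,\qquad(\Delta_Jc)(g)=\sum_{h\in BU_J/BU_I}c(gh)\qquad(I\subset J).$$
If $I$ has blocks of sizes $r_a$, then $S_I(k)$ is free of rank
$$[G:L_IU_I]\,q^{\ell(w_I)}=\frac{\#G\cdot q^{-d\sum_{a<b}r_ar_b}}{\prod_a\psi(r_a)}.\tag{1.5.1}$$

Put $S=S_\emptyset$. The inverse image under $\kappa$ of the open cube lies in $\sigma_0$ and is mapped homeomorphically. So restriction to basic alcoves is an isomorphism
$$H_n(Y,k)\xrightarrow{\ \cong\ }Z(k):=\{z\in S(k)\mid\Delta_{\{j\}}z=0\text{ for all }j\in[n]\}.\tag{1.5.2}$$

The next two identities are special to characteristic $p$. They underlie both Theorem A and Theorem B.

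**1.6 Lemma.** *Let $k$ be a field of characteristic $p$, $c\in S_I(k)$ and $g\in G$.*

(i) $\displaystyle\sum_{v\in\mathfrak S_I}\ \sum_{b\in B\cap L_I}\mathrm{sgn}(v)\,c(gbv)=(-1)^rc(g)$.

(ii) *For $J\supset I$ and $v\in\mathfrak S_I$,*
$$\sum_{h\in U_J/U_I}c(ghv)=\begin{cases}\mathrm{sgn}(w_Iw_J)\,(\Delta_Jc)(gvw_Iw_J)&\text{if }vw_I\in\mathfrak S_J,\\0&\text{otherwise.}\end{cases}$$

*Proof.* (i) We have $\sum_bc(gbv)=(q-1)^rq^{\ell(w_I)-\ell(v)}(\mathcal T_vc)(g)$. Only the term $v=w_I$ survives in $k$.

(ii) Let $H\subset U_J$ be the subgroup of matrices that are block diagonal for $I$. It is a complement to $U_I$. With $H_0=H\cap B$ we have $BU_J/BU_I=H/H_0$.

The function $h\mapsto c(ghv)$ on $H$ is right invariant under the $p$-group $H_0\cap vBv^{-1}$. So the sum vanishes unless this group is trivial. Triviality means that $w_Iv^{-1}$ keeps all roots of $H_0$ positive, that is, $vw_I\in\mathfrak S_J$.

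In that case write $v=v_1v_2$ with $v_2=w_Jw_I$ and $v_1\in\mathfrak S_J$. Then $v_1$ normalizes $H$, and $H_0v_2$ is a system of representatives for $Bv_2B/B$. The sum becomes
$$\sum_{h\in H/H_0}(\mathcal T_{v_2}c)(gv_1h)=\mathrm{sgn}(v_2)(\Delta_Jc)(gv_1).\qquad\square$$

## 2. Comparison with Volodin's space.

(2.1) The finite ring $R$ has stable rank one, and $\mathrm{SL}(r,R)$ is generated by elementary matrices. *Volodin's space* is the connected complex
$$V_r=\mathcal N\big(\mathrm{SL}(r,R),\{wU_{[n]}w^{-1}\}_{w\in\mathfrak S}\big).$$
Its homotopy groups $\pi_j(V_r)$ are Volodin's unstable groups $K_{j+1,r}(R)$. Its homotopy orbit space under $\mathrm{SL}(r,R)$ is the union of the classifying spaces of the groups $wU_{[n]}w^{-1}$. We use three theorems of Suslin [23], [24].

(2.1.1) The map $K_{i,r}(R)\to K_{i,r+1}(R)$ is surjective for $r\ge\mathrm{sr}(R)+i-1$ and bijective for $r\ge\mathrm{sr}(R)+i$. Thus, for our $R$ and $r\ge3$, the inclusion $V_r\to V_{r+1}$ is $(r-1)$-connected. In particular it is bijective on $H_j$ for $j\le r-2$.

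(2.1.2) The reduced integral homology of the homotopy orbit space vanishes in degree $j$ if $r\ge2j+1$.

(2.1.3) The union $V_\infty$ is homotopy equivalent to $\mathcal K$.

(2.2) Let $\Pi$ be the quotient of $\mathfrak S\times[0,1]^n$ by $(w,u)\sim(wv,u)$, $v\in\mathfrak S_{J(u)}$. This is the permutohedron with its cubical subdivision. Attach to $(w,u)$ the group $wU_{I(u)}w^{-1}$.

This family is good. Indeed, the faces of the permutohedron are dual to the cones of the arrangement $\{x_i=x_j\}$. The set $\Pi^E$ is the union of the faces dual to the cones in the open convex set
$$\{x\mid x_i>x_j\text{ whenever }(g-1)_{ij}\ne0\text{ for some }g\in E\},$$
and so it is homotopy equivalent to that set. Hence $V'_r=\mathrm{SL}(r,R)*\Pi$ is a model for $V_r$.

There is a $G$-equivariant cellular map
$$\pi:G*\Pi\to Y',\qquad(g,w,u)\mapsto(gw,u).$$
On both sides, replacing $g$, $w$, $u$ by $\mathrm{diag}(g,1)$, $\mathrm{diag}(w,1)$, $(u,1)$ defines stabilization from rank $r$ to rank $r+1$. Stabilization commutes with $\pi$, and on nerves it induces the inclusion $V_r\to V_{r+1}$.

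**2.3 Proposition.** *Up to equivariant quasi-isomorphism, the map induced by $\pi:V'_r\to Y'$ on $\mathbb F_p$-chains is a split surjection of complexes of $\mathbb F_p[\mathrm{SL}(r,R)]$-modules.*

*Proof.* Index the cells of $G*\Pi$ with $I(u)=I$ and $J(u)=[n]$ by the pairs $(gw,w)\in G/U_I\times\mathfrak S$. The argument of (1.5) applies, with Coxeter complexes in place of Tits buildings. It gives a quasi-isomorphic subcomplex $D_\bullet=\bigoplus D_I$ of the cellular chains, where
$$D_I=\{f:G/U_I\times\mathfrak S\to\mathbb F_p\mid f(gv,wv)=\mathrm{sgn}(v)f(g,w)\text{ for }v\in\mathfrak S_I\}.$$
Its differential sums over $U_J/U_I$ in the first variable, with the same signs as in $S_\bullet$. The map to $S_\bullet$ is
$$(\pi f)(g)=\sum_{w\in\mathfrak S}\ \sum_{b\in B\cap L_I}f(gb,w).$$

Define a $G$-map $\iota:S_I(\mathbb F_p)\to D_I$ by
$$(\iota c)(g,w)=\begin{cases}\mathrm{sgn}(w^{-1}w_I)\,c(gw^{-1}w_I)&\text{if }w\in\mathfrak S_I,\\0&\text{otherwise.}\end{cases}$$
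Lemma 1.6(ii), with $v=w^{-1}w_I$, says that $\iota$ is a chain map. Lemma 1.6(i) says that $\pi\iota=(-1)^r$.

Finally, $g\mapsto g\cdot\mathrm{diag}(\det g^{-1},1,\dots,1)$ defines an $\mathrm{SL}(r,R)$-equivariant retraction $G*\Pi\to V'_r$ that commutes with $\pi$. Composing $(-1)^r\iota$ with it gives the required section. $\square$

(2.4) *Proof of Theorem B.* For $r=2$ the assertion is that $Y$ is connected. Let $r\ge3$. By Proposition 2.3, $\pi$ is surjective on mod $p$ homology in all degrees. We show that it is injective in degrees $j\le r-2$.

First work in a large rank $r'\ge2r$, and put $H=\mathrm{SL}(r',R)$. The image of $V'_{r'-1}$ in $V'_{r'}$ is fixed pointwise by $U_{\{r'-1\}}$, and the normal closure of this group is $H$. By (2.1.1), $H$ therefore acts trivially on $H_j(V'_{r'},\mathbb F_p)$ for $j\le r-2$.

Let $D'$ be the kernel of the split surjection of Proposition 2.3 in rank $r'$. We have $H_0(D')=0$. Suppose $j\le r-2$ is minimal with $H_j(D')\ne0$. Then the hyperhomology in degree $j$ is
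$$\mathbb H_j(H,D')=H_j(D')_H=H_j(D')\ne0.$$
But this is a direct summand of the mod $p$ homology of the homotopy orbit space, which contradicts (2.1.2). So in rank $r'$, the map $\pi$ is bijective on $H_j(\,\cdot\,,\mathbb F_p)$ for $j\le r-2$.

By (2.1.1), the composite from $V'_r$ through $V'_{r'}$ to the space $Y'$ of rank $r'$ is injective on these groups. It factors through the map $\pi$ of rank $r$, which is therefore injective too.

Thus the mapping cone of $\pi:V'_r\to Y'$ has no reduced mod $p$ homology in degrees $\le r-1$. It is a finite complex, so the same holds with coefficients in $\mathbb Z_{(p)}$. Now apply Proposition 1.4, (2.1.1) and (2.1.3). $\square$

## 3. Products of Eisenstein series and their residues.

(3.1) Let $\lambda:\Omega^r\to\mathcal{BT}$ be the building map, and $\boldsymbol F=\lambda^{-1}(\mathcal W)$ the fundamental domain of [11], (1.15). On $\boldsymbol F$ we have $\lambda(\boldsymbol\omega)=(\log_q|\omega_i|)_i$ and
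$$\Big|\sum a_i\omega_i\Big|=\max|a_i\omega_i|\qquad(a_i\in K_\infty).\tag{3.1.1}$$

Put $\Lambda=\sum A\omega_j$ and $\Lambda_i=\sum_{j>i}A\omega_j$. Write $e_L(z)=z\prod_{0\ne l\in L}(1-z/l)$ for the exponential of a lattice $L$. We represent row vectors $v\in R^r$ by polynomials of degree $<d$, and define
$$t_v=e_{N\Lambda}(v\boldsymbol\omega),\qquad t_i=e_{N\Lambda}(\omega_i),\qquad s_i=t_i/t_r,\qquad y_i=e_{N\Lambda_i}(\omega_i).$$
The function $t_v$ is $\mathbb F$-linear in $v$. For $v\ne0$, the function $N/t_v$ is the weight one Eisenstein series $E_{v/N}$ ([11], (2.4.3)). The $s_i$ are units on the algebraic variety $M$. The $y_i$ are units on $\Omega^r$, with $y_r=1$.

Write $d\boldsymbol\omega=d\omega_1\wedge\dots\wedge d\omega_n$ and $\mathrm{dlog}\,\boldsymbol\omega=d\boldsymbol\omega/(\omega_1\cdots\omega_n)$, and likewise for $\boldsymbol y$ and $\boldsymbol s$. The function $y_i$ depends only on $\omega_i,\dots,\omega_n$, and $\partial y_i/\partial\omega_i=1$. Hence $d\boldsymbol y=d\boldsymbol\omega$.

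For a $\Gamma(N)$-invariant holomorphic form $\eta=f\,d\boldsymbol\omega$, put
$$\Phi(\eta)=\eta/\mathrm{dlog}\,\boldsymbol y=f\,y_1\cdots y_n.$$
We call $\eta$ *bounded* if all $\Phi(g^*\eta)$, $g\in G$, are bounded on $\boldsymbol F$. We call it *decaying* if they tend to $0$ on $\boldsymbol F$, uniformly as $|\omega_1|\to\infty$. These forms make up spaces $\mathcal D_b$ and $\mathcal D_0$. Since the inverse image of each alcove is affinoid, $\mathcal D_0\subset\mathcal D_b$.

**3.2 Lemma.** *The following hold on $\boldsymbol F$.*

(i) *If $v\ne0$ and $|w\boldsymbol\omega|\le|v\boldsymbol\omega|$, then $|t_w/t_v|\le|w\boldsymbol\omega|/|v\boldsymbol\omega|$.*

(ii) $|t_i/y_i-1|\le q^{-d}$ *and* $|s_i/y_i-1|\le q^{-d}$.

(iii) $|y_i|\ge|\omega_i|$ *and* $|y_1|\ge q^{-d}|\omega_1|^2$.

*Proof.* By (3.1.1), $|v\boldsymbol\omega-l|=\max(|v\boldsymbol\omega|,|l|)$ for $l\in N\Lambda$. Hence
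$$|t_v|=|v\boldsymbol\omega|\prod_{0\ne l\in N\Lambda}\max(1,|v\boldsymbol\omega/l|).$$
This gives (i). Next, $t_i/y_i$ is the product of the $1-\omega_i/l$ over $l\in N\Lambda\setminus N\Lambda_i$, and these $l$ satisfy $|l|\ge q^d|\omega_i|$. This gives (ii). Part (iii) follows from (ii) and the displayed formula, using the factor $l=N$ for the second inequality. $\square$

(3.3) The form $\varepsilon=d\boldsymbol\omega/(t_1\cdots t_r)$ is $\Gamma(N)$-invariant. For $b\in G$ with rows $b_1,\dots,b_r$, the transformation rule of the Eisenstein series gives
$$b^*\varepsilon=\frac{\det b\cdot d\boldsymbol\omega}{t_{b_1}\cdots t_{b_r}},\qquad\varphi_b:=\Phi(b^*\varepsilon)=\det b\,\prod_{i=1}^r\frac{y_i}{t_{b_i}}.$$
For $z\in S(C_\infty)$ we define
$$\Theta(z)=(-1)^r\sum_{b\in G}z(b^{-1})\,b^*\varepsilon.\tag{3.3.1}$$
Then $g^*\Theta(z)=\Theta(z(g\,\cdot))$ for $g\in G$. We write $\|\cdot\|$ for the maximum norm of functions on $G$, and put $\delta_j=q^d|\omega_{j+1}/\omega_j|$.

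**3.4 Proposition.** *Let $0\ne z\in S(C_\infty)$ and $\boldsymbol\omega\in\boldsymbol F$, and put $\varphi=\Phi(\Theta(z))(\boldsymbol\omega)$.*

(i) $|\varphi|\le\|z\|$.

(ii) *If $\Delta_{\{j\}}z=0$, then $|\varphi|\le\delta_j\|z\|$.*

(iii) *Let $I=\emptyset$, or let $I=\{j\}$ and $\delta_j<1$. Suppose that $1<|\omega_i/\omega_{i'}|<q$ whenever $i<i'$ lie in the same block of $I$. Then $|\varphi-(\Delta_Iz)(1)|<\|z\|$.*

*Proof.* (i) Permuting the rows of $b$ changes $\varphi_b$ only by a sign. So in estimating $\varphi_b$ we may assume that all $b_{ii}$ are non-zero. Then $|b_i\boldsymbol\omega|\ge|\omega_i|$, and Lemma 3.2 gives
$$|\varphi_b|\le\prod_i|\omega_i|/|b_i\boldsymbol\omega|\le1.\tag{3.4.1}$$

(ii) We may assume $\delta_j<1$. Let $W\subset R^r$ be the submodule where the first $j$ coordinates vanish, and $P\subset G$ its stabilizer. We have $|w\boldsymbol\omega|\le\delta_j|\omega_j|$ for $w\in W$, and $|v\boldsymbol\omega|\ge|\omega_j|$ for $v\notin W$.

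If $b\notin\mathfrak SP$, then after the reordering in (i) some row $b_i$ with $i>j$ lies outside $W$. So $|\varphi_b|\le\delta_j$ by (3.4.1).

If $b\in\mathfrak SP$ and $h\in U_{\{j\}}$, then passing from $b$ to $bh$ fixes the rows in $W$ and changes the other rows by elements of $W$. Additivity of $t_v$ and Lemma 3.2(i) give $|\varphi_{bh}-\varphi_b|\le\delta_j$.

It remains to see that the coefficients in (3.3.1) sum to zero over each such coset $bU_{\{j\}}$. Write $b^{-1}=gv$ with $g\in P$ and $v\in\mathfrak S$. As $g$ normalizes $U_{\{j\}}$, the sum in question is $\sum_{h\in U_{\{j\}}}z(ghv)$. It vanishes by Lemma 1.6(ii).

(iii) By (3.4.1), $|\varphi_b|<1$ unless the reordered rows satisfy $|b_i\boldsymbol\omega|=|\omega_i|$ for all $i$. Under our assumptions this means $b=wb'$ with $w\in\mathfrak S$ and $b'\in BU_I$. In that case $|t_{b'_i}-b'_{ii}t_i|<|t_i|$, so $|\varphi_b-\mathrm{sgn}(w)|<1$. Up to an error smaller than $\|z\|$, the value $\varphi$ is therefore
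$$(-1)^r\sum_{h\in BU_I/B}\ \sum_{b\in B}\ \sum_{w\in\mathfrak S}\mathrm{sgn}(w)\,z(hbw).$$
This equals $(\Delta_Iz)(1)$ by Lemma 1.6(i). $\square$

(3.5) The inverse image under $\lambda$ of the interior of $\sigma_0$ is the polyannulus $q>|\omega_1|>\dots>|\omega_n|>1$. Every alcove is $\gamma\sigma_0$ for some $\gamma\in\mathrm{GL}(r,K_\infty)$ with $|\det\gamma|=1$.

The *residue* $(\mathrm{Res}\,\eta)(\gamma\sigma_0)$ is the constant Laurent coefficient of $\gamma^*\eta/\mathrm{dlog}\,\boldsymbol\omega$ on this polyannulus. It is independent of $\gamma$, by the invariance of residues under change of coordinates. For an alcove $\sigma\subset\mathcal W$ it is, up to sign, the constant coefficient of $\eta/\mathrm{dlog}\,\boldsymbol\omega$ over the interior of $\sigma$.

We write $\mathrm{Res}_0\,\eta\in C_\infty^{G/B}$ for the restriction to basic alcoves. Over the interior of $\sigma_0$ we have $|y_i/\omega_i-1|<1$. So Proposition 3.4(iii), applied with $I=\emptyset$ to all translates of $z$, gives
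$$\|\mathrm{Res}_0\,\Theta(z)-z\|<\|z\|\qquad(0\ne z\in S(C_\infty)).\tag{3.5.1}$$

**3.6 Lemma.** *Each non-zero $\eta\in\mathcal D_b$ has a scalar multiple whose residues are integral and reduce to a non-zero $\overline{\mathbb F}$-valued harmonic cochain.*

*Proof.* By Lemma 3.2(iii), the functions
$$g^*\eta/\mathrm{dlog}\,\boldsymbol\omega=\Phi(g^*\eta)\prod_i\omega_i/y_i$$
tend to $0$ on $\boldsymbol F$ as $|\omega_1|\to\infty$. The supremum of their absolute values over $G\times\boldsymbol F$ is therefore attained. We scale it to $1$.

We use the standard strictly semistable formal model of $\Omega^r$ ([19], see also [17]). It has one affine chart with generic fiber $\lambda^{-1}(\sigma)$ for each alcove $\sigma$. If $\sigma\subset\mathcal W$, then $\mathrm{dlog}\,\boldsymbol\omega$ generates the relative dualizing sheaf on this chart. The closed strata of the special fiber correspond to the simplices of $\mathcal{BT}$. They are products of iterated blow-ups of projective spaces, hence smooth, projective and rational.

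As the special fiber is reduced, $\eta$ extends to the model and has non-zero reduction. On some component, this reduction is a non-zero top form with at most logarithmic poles along the smaller strata. A smooth projective rational variety of positive dimension has no non-zero regular top form. So our form has a non-zero residue on a smaller stratum. Repeating the argument, we reach a point stratum with non-zero iterated residue.

The point strata correspond to the alcoves. The iterated residues there, taken in the order of types, are the reductions of the values of $\mathrm{Res}\,\eta$, up to a common sign. Harmonicity is the residue theorem on the one-dimensional strata, which correspond to the panels. $\square$

The *reduction* of a subspace of $C_\infty^{G/B}$ is the image of its unit ball in $\overline{\mathbb F}^{G/B}$. It has the same dimension as the subspace.

**3.7 Proposition.** *The map $\Theta$ induces isomorphisms $S(C_\infty)\cong\mathcal D_b$ and $Z(C_\infty)\cong\mathcal D_0$. The map $\mathrm{Res}_0$ is injective on $\mathcal D_b$, and the reduction of $\mathrm{Res}_0(\mathcal D_0)$ is $Z(\overline{\mathbb F})$.*

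*Proof.* A non-zero invariant harmonic cochain with values in $\overline{\mathbb F}$ restricts to an element of $S(\overline{\mathbb F})$, which is non-zero by Lemma 1.2(i). So Lemma 3.6 shows that $\mathrm{Res}_0$ is injective on $\mathcal D_b$, and that its image reduces into $S(\overline{\mathbb F})$. Hence $\dim\mathcal D_b\le\dim S(C_\infty)$. By Proposition 3.4(i) and (3.5.1), $\Theta$ embeds $S(C_\infty)$ into $\mathcal D_b$. This proves the first isomorphism.

If $|\omega_1|\to\infty$ on $\boldsymbol F$, then $\min_j\delta_j\to0$. So $\Theta(Z(C_\infty))\subset\mathcal D_0$ by Proposition 3.4(ii).

Choose a complement $Z'$ to $Z(\mathbb F_p)$ in $S(\mathbb F_p)$, and let $0\ne z\in Z'\otimes C_\infty$. An injective linear map defined over $\mathbb F_p$ preserves maximum norms. Hence $|(\Delta_{\{j\}}z)(g)|=\|z\|$ for some $j$ and $g$. By Proposition 3.4(iii), $|\Phi(g^*\Theta(z))|=\|z\|$ at points of $\boldsymbol F$ with arbitrarily large $|\omega_1|$. So $\Theta(z)$ is not decaying, which proves the second isomorphism.

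The last assertion follows from (3.5.1). $\square$

## 4. Regular differential forms.

(4.1) Call $x\in\mathcal W$ *generic* if $1,x_1,\dots,x_n$ are linearly independent over $\mathbb Q$. Let $\mathcal H_x$ be the ring of Laurent series $\sum_{m\in\mathbb Z^n}a_m\boldsymbol\omega^m$ with $|a_m|q^{\langle m,x\rangle}\to0$. Its norm $|\cdot|_x$ is the maximum of these numbers. Each non-zero element has a unique dominant term, so $\mathcal H_x$ is a complete valued field.

Expansion over the alcove containing $x$ embeds $\mathcal O(\Omega^r)$, and hence the function field $C_\infty(M)$, into $\mathcal H_x$. For $h\in\mathcal O(\Omega^r)$ and an alcove $\sigma\subset\mathcal W$, we have the maximum principle
$$\max_{\lambda^{-1}(\sigma)}|h|=\sup\{|h|_x:x\in\sigma\text{ generic}\}.\tag{4.1.1}$$
Indeed, the left side is the largest of the norms attached to the components of the chart of $\sigma$. These are the limits of $|h|_x$ at the vertices of $\sigma$.

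The next lemma says that the $y_i$ are the right logarithmic coordinates on the quotient $M$.

**4.2 Lemma.** (i) *For generic $x$ and $h_1,\dots,h_n\in C_\infty(M)$,*
$$|dh_1\wedge\dots\wedge dh_n/\mathrm{dlog}\,\boldsymbol y|_x\le|h_1\cdots h_n|_x.$$

(ii) *The function $\mathrm{dlog}\,\boldsymbol s/\mathrm{dlog}\,\boldsymbol y$ has absolute value $1$ everywhere on $\boldsymbol F$.*

*Proof.* Put $\mu_i=\#\{l\in N\Lambda_i:|l|_x<|\omega_i|_x\}$. By (1.1), the group $\Gamma(N)_x$ consists of the substitutions $\omega_i\mapsto\omega_i+l_i$ with such $l_i$. It has order $\mu=\mu_1\cdots\mu_n$, acts faithfully on $\mathcal H_x$, and fixes each $y_i$.

The dominant term of $y_i$ is a constant times $\omega_i^{\mu_i}$ times a Laurent monomial in $\omega_{i+1},\dots,\omega_n$. So the Laurent series in $y_1,\dots,y_n$ that converge for $|\cdot|_x$ form a complete subfield $\mathcal H'_x$. The norm of such a series is the maximum of the norms of its terms.

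Each Laurent monomial in $\boldsymbol\omega$ equals $c\,\boldsymbol\omega^a\boldsymbol y^m(1+\theta)$, where $c\in C_\infty$, $0\le a_i<\mu_i$, and $|\theta|_x$ is bounded by a constant $<1$ that depends only on $x$. By successive approximation, these $\mu$ monomials $\boldsymbol\omega^a$ span $\mathcal H_x$ over $\mathcal H'_x$. Artin's theorem now shows that $\mathcal H'_x$ is the whole fixed field of $\Gamma(N)_x$. In particular it contains $C_\infty(M)$.

The operators $y_j\,\partial/\partial y_j$ do not increase norms on $\mathcal H'_x$. This gives (i).

By Lemma 3.2(ii), $s_i=y_i(1+\theta_i)$ with $\theta_i\in\mathcal H'_x$ and $|\theta_i|_x\le q^{-d}$. Hence $|\mathrm{dlog}\,\boldsymbol s/\mathrm{dlog}\,\boldsymbol y-1|_x\le q^{-d}$ for all generic $x$. Part (ii) follows from (4.1.1). $\square$

**4.3 Theorem.** *A $\Gamma(N)$-invariant holomorphic $n$-form on $\Omega^r$ comes from $H^0(X,\Omega^n_X)$ if and only if it is decaying.*

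*Proof.* *Decaying implies regular.* Regard $\eta\in\mathcal D_0$ as an analytic form on $M$. As $M$ is affine, $X\setminus M$ is a divisor. Consider an affinoid open of $X$ on which the reduced boundary has an equation $h$ and $\Omega^n_X$ has a generator $\eta_0$.

Each form $\alpha_g=(g^{-1})^*\mathrm{dlog}\,\boldsymbol s$ is a product of logarithmic differentials of algebraic units on $M$. So it has at most simple poles, and $h\alpha_g/\eta_0$ is bounded on our affinoid. Every point of $M$ is represented by some $g\boldsymbol\omega$ with $g\in G$ and $\boldsymbol\omega\in\boldsymbol F$. At such a point of the affinoid, Lemma 4.2(ii) gives
$$|h\eta/\eta_0|=|\Phi(g^*\eta)(\boldsymbol\omega)|\cdot|h\alpha_g/\eta_0|.$$
Thus $h\eta/\eta_0$ is bounded, and it extends analytically across the boundary by the Riemann extension theorem [3].

Along a sequence converging to a boundary point we have $|\omega_1|\to\infty$, since the points with bounded $|\omega_1|$ lie in an affinoid subdomain of $M$. So the extension vanishes on the boundary and is divisible by $h$. Hence $\eta$ is analytic on $X$, and algebraic by GAGA.

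*Regular implies decaying.* The space $H^0(X,\Omega^n_X)$ is a birational invariant, so it is stable under $G$. It therefore suffices to show that $\Phi(\eta)\to0$ on $\boldsymbol F$ for each regular $\eta$.

Suppose not. By (4.1.1) there are $\epsilon>0$ and generic points $x^{(\nu)}$ with $x_1^{(\nu)}\to\infty$ and $|\Phi(\eta)|_{x^{(\nu)}}\ge\epsilon$. The norms $|\cdot|_{x^{(\nu)}}$ on $C_\infty(M)$ define points $\xi_\nu$ of the Berkovich space of $X$. This space is compact. Let $\xi$ be a cluster point, and $\mathfrak x\in X$ the scheme-theoretic point below it. Since $|s_1|_{x^{(\nu)}}\to\infty$, the point $\mathfrak x$ does not lie in $M$.

Choose étale coordinates $h_1,\dots,h_n$ on a Zariski neighborhood of $\mathfrak x$ with $h_1(\mathfrak x)=0$. To find them, use a smooth closed point of the closure of $\mathfrak x$. Write $\eta=h_0\,dh_1\wedge\dots\wedge dh_n$ with $h_0$ regular there. By Lemma 4.2(i),
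$$|h_0h_1\cdots h_n|(\xi_\nu)\ge\epsilon\quad\text{for all }\nu.$$
But $|h_0h_1\cdots h_n|$ is continuous near $\xi$ and vanishes at $\xi$. This is a contradiction. $\square$

(4.4) *Proof of Theorem A.* By Theorem 4.3 and Proposition 3.7,
$$H^0(X,\Omega^n_X)=\Theta(Z(C_\infty)).$$
This gives the assertion on Eisenstein series. Moreover, $\mathrm{Res}_0$ maps this space isomorphically onto a subspace $\mathcal E\subset C_\infty^{G/B}$ with reduction $Z(\overline{\mathbb F})$. It remains to determine the residues exactly.

The Cartier operator $\mathcal C$ acts on $H^0(X,\Omega^n_X)$ and commutes with $G$. Since $\mathrm{dlog}\,\boldsymbol s\ne0$, the elements $s_1,\dots,s_n$ form a $p$-basis of both $C_\infty(M)$ and $\mathcal H_x$. So $\mathcal C$ may be computed in $\mathcal H_x$. In the $p$-basis $\omega_1,\dots,\omega_n$ of that field it reads
$$\mathcal C\Big(\sum a_m\boldsymbol\omega^m\,\mathrm{dlog}\,\boldsymbol\omega\Big)=\sum a_{pm}^{1/p}\boldsymbol\omega^m\,\mathrm{dlog}\,\boldsymbol\omega.$$
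Hence $\mathrm{Res}\,\mathcal C\eta=(\mathrm{Res}\,\eta)^{1/p}$ on every alcove.

It follows that $\mathcal E$ is stable under taking $p$-th roots of coordinates, so it is defined over $\mathbb F_p$. Comparing reductions gives $\mathcal E=Z(C_\infty)$.

Now let $z\in H_n(Y,\mathbb F_p)$. By (1.5.2) there is a unique regular form $\eta_z$ whose residues agree with $z$ on basic alcoves. Uniqueness gives $\mathcal C\eta_z=\eta_z$, so all residues of $\eta_z$ lie in $\mathbb F_p$. They equal their own reductions, and are therefore harmonic by Lemma 3.6. Lemma 1.2 gives $\mathrm{Res}\,\eta_z=z^\sharp$. The theorem follows by linearity. $\square$

## 5. The genus formula. Examples and concluding remarks.

(5.1) We first compute the homology of $\mathcal K$. The ring $R$ is a product of rings $k[t]/(t^e)$, with $k=A/\mathfrak p$ and $e=e_{\mathfrak p}$. By Quillen [21] and Hesselholt–Madsen [16], for $i\ge1$ the group $K_{2i}(k[t]/(t^e))$ vanishes and $K_{2i-1}(k[t]/(t^e))$ is finite. The $p$-part of the latter is the quotient $\mathbf W_{ie}(k)/V_e\mathbf W_i(k)$ of big Witt vectors, where $V_e$ is the Verschiebung.

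The group $\mathbf W_{ie}(k)/p$ is a sum of copies of $k$, one for each $j\le ie$ prime to $p$. The image of $V_e$ consists of the copies with $e\mid j$. So $K_{2i-1}(R)$ has $p$-rank $\rho_i$.

The spectrum $K(R)_{(p)}$ is a module over $K(\mathbb F_p)_{(p)}\simeq H\mathbb Z_{(p)}$, hence a product of Eilenberg–MacLane spectra. Therefore
$$\mathcal K_{(p)}\simeq\prod_{i\ge2}K\big(K_{2i-1}(R)_{(p)},\,2i-2\big).\tag{5.1.1}$$
The mod $p$ Poincaré series of $K(\mathbb Z/p^a,k)$ does not depend on $a\ge1$ [6]. It follows that $\dim H_j(\mathcal K,\mathbb F_p)=\beta_j$. The reduced rational homology of $\mathcal K$ is zero.

(5.2) *Proof of Theorem C.* The exact sequence is the universal coefficient sequence for $H_n(Y,C_\infty)$, rewritten by means of Lemma 1.2(ii) and Theorems A and B.

Computing the Euler characteristic of $Y$ over $\mathbb Q$, over $\mathbb F_p$, and from the complex $S_\bullet$, we get
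$$1+(-1)^nm_r(N)=\sum_{j=0}^{r-2}(-1)^j\beta_j+(-1)^np_g(M)=\sum_{I\subset[n]}(-1)^{n-\#I}\,\mathrm{rk}\,S_I.$$
Both formulas follow from this, (1.5.1), and $\#G=(q-1)\,\#\mathrm{SL}(r,R)$.

By (5.1.1), the space $\mathcal K_{(p)}$ is always simply connected, and it is contractible if $N$ is squarefree. This gives the vanishing statement.

If $N$ is not squarefree, then $\rho_2>0$, so some $K(\mathbb Z/p^a,2)$ is a factor of $\mathcal K_{(p)}$. The powers of its mod $p$ fundamental class pull back non-trivially to $K(\mathbb Z,2)=\mathbb{CP}^\infty$. They therefore pair non-trivially with integral homology classes. So the finite group $H_{2k}(\mathcal K,\mathbb Z)$ has $p$-torsion for each $k\ge1$. $\square$

**5.3 Example.** For $r=2$, Theorem C gives
$$p_g=1+\#\mathrm{SL}(2,A/N)\,\frac{q^d-q-1}{q^d(q^2-1)},$$
which is the formula of Goss and Gekeler ([11], (8.4.2)).

We always have $\beta_1=0$ and $\beta_2=\beta_3=\rho_2$. So $p_g(M^r(N))=m_r(N)$ holds for all $N$ when $r=3$ or $r=5$, whereas
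$$p_g(M^4(N))=m_4(N)+\dim_{\mathbb F_p}K_3(A/N)/p.$$

**5.4 Example.** For $q=2$ and $N=T^2$ we have $\rho_2=2$, and the values are as follows.

| $r$ | $m_r(N)$ | $p_g(M^r(N))$ |
|---|---|---|
| 2 | 5 | 5 |
| 3 | 927 | 927 |
| 4 | 1311233 | 1311235 |

On the threefold $M^4(T^2)$, the reductions of integral cuspidal harmonic cochains thus span a subspace of codimension two in the regular $3$-forms.

**5.5 Remark.** The forms $\eta_z$ of (4.4) are fixed by the Cartier operator and span $H^0(X,\Omega^n_X)$. By Serre duality, Frobenius therefore acts bijectively on $H^n(X,\mathcal O_X)$. For $r=2$ this is the ordinarity of the Drinfeld modular curve.

**5.6 Question.** We have treated only the ring $\mathbb F_q[T]$, principal congruence subgroups, and forms of top degree. Is $H^j(X,\mathcal O_X)\cong H^j(Y,C_\infty)$ also for $0<j<n$? We have not proved this. By Theorem B it would mean that $\dim H^j(X,\mathcal O_X)=\beta_j$ for all $r\ge j+2$.
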